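\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[british]{babel}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathscr{A}}
\renewcommand{\O}{\mathscr{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
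\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\codimAe}{\operatorname{codim}_{\A_e}}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Derlog}{Derlog}
\renewcommand{\phi}{\varphi}

\title[The range of the generalised Mond conjecture]{Mappings of corank two and the range of the generalised Mond conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the dimensions and coranks in which the generalised Mond conjecture holds for $\A$-finite mappings $f:(X,S)\to(\C^{n+1},0)$ on an \textsc{icis} of dimension $n\geq2$. In corank two it is true for $n\leq7$ and false in every nice dimension $n\geq 8$, even when $X$ is smooth. Without a bound on the corank it is true exactly for $n\leq5$. It is true for all $n$ in corank one, and in all nice dimensions when the local algebras of $f$ are quotients of $\C\{x,y\}/(xy)$.
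\end{abstract}

\maketitle

\section{Introduction}

The Milnor number of an isolated hypersurface singularity bounds its Tjurina number from above, and the two agree in the weighted homogeneous case. Mond \cite{Mo} proposed an analogue for the image of an $\A$-finite germ $(\C^n,S)\to(\C^{n+1},0)$, in which these numbers are replaced by the image Milnor number and the $\A_e$-codimension. Through the deformation theory of Mond and Montaldi \cite{MM}, the question also makes sense when the source is an isolated complete intersection singularity (\textsc{icis}). For the image Milnor number to be defined, we always assume that $(n,n+1)$ are nice dimensions, that is, $n\leq14$, or that the corank is at most one.

\begin{conjecture}[Generalised Mond conjecture]
If $f:(X,S)\to(\C^{n+1},0)$ is $\A$-finite and $(X,S)$ is an \textsc{icis} of dimension $n$, then $\mu_I(X,f)\geq\codimAe(X,f)$, and equality holds when the image $(Y,0)$ is weighted homogeneous.
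\end{conjecture}

For smooth $X$, the cases $n=1,2$ are due to Mond and to de Jong and van Straten \cite{Mo,Mo2,dJvS}, and Rim\'anyi \cite{Ri} has recently settled monogerms of corank one with $n=3$. For singular $X$, Ament and Nu\~no-Ballesteros \cite{AN} treated plane curves. Fern\'andez-Hern\'andez and Nu\~no-Ballesteros \cite{FN} proved the case $n=2$ by extending the Jacobian module of Fern\'andez de Bobadilla, Nu\~no-Ballesteros and Pe\~nafort-Sanchis \cite{BNP}. Their paper is our starting point.

The \emph{local algebras} of $f$ are the rings $\O_{X,x}/f^*\m_{n+1}\cdot\O_{X,x}$, for $x\in S$, and the \emph{corank} of $f$ is the largest of their embedding dimensions. We call a local algebra \emph{nodal} if it is a quotient of $\C\{x,y\}/(xy)$. This covers corank at most one, and also the corank two algebras defined by $(xy,x^a+y^b)$ and $(xy,x^a,y^b)$. For a reduced equation $g$ of $Y$, with Jacobian ideal $J(g)$, put $K(g)=(J(g)+(g))/J(g)$.

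\begin{theorem}\label{main}
Let $f:(X,S)\to(\C^{n+1},0)$ be an $\A$-finite mapping on an \textsc{icis} of dimension $n\geq2$. Assume one of the following:
\begin{enumerate}
\item[(a)] $n\leq5$;
\item[(b)] $n\leq7$ and $f$ has corank at most two;
\item[(c)] all the local algebras of $f$ are nodal.
\end{enumerate}
Then
\begin{equation}\label{formula}
\mu_I(X,f)=\codimAe(X,f)+\dim_\C K(g).
\end{equation}
In particular, the generalised Mond conjecture holds for $(X,f)$.
\end{theorem}

Neither bound on $n$ can be improved, even for the original conjecture.

\begin{theorem}\label{sharp}
\begin{enumerate}
\item For $n=6$, formula \eqref{formula} holds if and only if $f$ has corank at most two. For $n=8$, it fails for every $f$ of corank two having a local algebra $\C\{x,y\}/I$ with $I\subset\m^3$.
\item Let $c=2$ and $8\leq n\leq14$, or let $c=3$ and $6\leq n\leq14$. There is a weighted homogeneous $\A$-finite germ $f:(\C^n,0)\to(\C^{n+1},0)$ of corank $c$ with $\mu_I(f)<\codimAe(f)$.
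\end{enumerate}
\end{theorem}

Thus the conjecture holds for all germs of dimension $n\geq 2$ and corank at most $c$ if and only if $c\leq1$, or $c=2$ and $n\leq7$, or $n\leq5$. We do not obtain a complete classification by local algebras. In particular, for $n\geq8$ we leave open the algebras of corank two whose quadratic relations are spanned by a square.

The proof compares the Jacobian module with the logarithmic forms along the image of a stable unfolding. Unlike the discriminants of Damon and Mond \cite{DM}, this image is not a free divisor in general. It suffices, however, that its logarithmic $q$-forms have projective dimension at most $q$ for $q<n$. This is a partial version of the tameness of Orlik and Terao \cite{OT}, which is used in a similar way for critical sets on arrangements in \cite{CDFV}. We test it through residues on multiple point spaces. These are taken to be Hilbert schemes, following Kleiman \cite{Kl}, and the residues are alternating forms, in the spirit of Goryunov and Mond \cite{GM}.

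\section{Mappings on \textsc{icis} and the Jacobian module}

We use the definitions of \cite[Section 2]{FN}, and refer to \cite{MN} for Mather's theory of stable mappings. Let $F:\cX\to V$ be a small finite representative of a stable unfolding of $(X,f)$. Here $\cX$ is smooth and $V\subset\C^{n+1}\times\C^r$ has coordinates $(y,u)$, where $u$ comprises all the parameters, including those that deform $X$. Let $G$ be a reduced equation of $\cY=F(\cX)$ with $G(y,0)=g(y)$. After adding a trivial parameter $t$ and multiplying by $e^t$, we may assume that $G\in J(G)$. The relative Jacobian module is then
\[
M=M_{\rm rel}(G)=J(G)/J_y(G),\qquad J_y(G)=(\partial G/\partial y_1,\dots,\partial G/\partial y_{n+1}).
\]

\begin{theorem}[{\cite[4.3, 4.5, 5.1, 5.2 and 6.1]{FN}}]\label{FN}
Let $n\geq 2$. The module $M$ is finite over $\O_r$, its rank over $\O_r$ is $\mu_I(X,f)$, and
\[
\dim_\C M/\m_rM=\codimAe(X,f)+\dim_\C K(g).
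\]
Over a generic parameter $u$, the support of $M$ does not meet $\cY$.
\end{theorem}

Hence \eqref{formula} holds if and only if $M$ is free over $\O_r$. By the Auslander--Buchsbaum formula, this means that $\pd M\leq n+1$, where projective dimensions are always taken over $\O_V$. Otherwise the left-hand side of \eqref{formula} is the smaller one. Note also that $\cY\cap\supp M$ has codimension at least $n+2$ in $V$.

We shall often use the following fact \cite{ST}. If $\cF$ is coherent and $T\subset V$ is a closed analytic set of codimension at least $\pd\cF+t$, then $\depth_T\cF\geq t$, that is, $\mathcal H^i_T(\cF)=0$ for $i<t$. Writing $j$ for the inclusion of $V\setminus T$, we get $\cF=j_*j^*\cF$ if $t\geq2$, and $R^1j_*j^*\cF=0$ if $t\geq3$.

\section{Relation between the Jacobian module and logarithmic forms}

Let $L^q=\Omega^q_V(\log\cY)$ be the sheaf of meromorphic $q$-forms $\omega$ such that $G\omega$ and $dG\wedge\omega$ are holomorphic \cite{Sa}. These sheaves are reflexive, and they are closed under $d$ and exterior products.

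\begin{proposition}\label{reduction}
Assume that $\pd L^q\leq q$ for all $q\leq n-2$.
\begin{enumerate}
\item If $\pd L^{n-1}\leq n-1$, then \eqref{formula} holds.
\item Let $\Sigma\subset\cY$ be a closed analytic set of codimension at least $n+2$. If $\depth_\Sigma L^{n-1}=2$ at the origin, then $M$ has a non-zero element killed by a power of $G$.
\end{enumerate}
\end{proposition}

An element as in (2) is $\O_r$-torsion by Theorem \ref{FN}, so its existence always contradicts \eqref{formula}.

\begin{proof}
Let $Z$ be the reflexive sheaf of fields $\xi=\sum\xi_i\partial/\partial y_i$ with $\xi(G)=0$, so that
\begin{equation}\label{Z}
0\to Z\to\O_V^{n+1}\to J(G)\to M\to0
\end{equation}
is exact. Let $\Pi$ be the vector space with basis $dG/G,du_1,\dots,du_r$. Exterior multiplication gives a complex
\begin{equation}\label{koszul}
0\to\Sym^{n-1}\Pi\otimes L^0\to\dots\to\Pi\otimes L^{n-2}\to L^{n-1}\to Z\to0.
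\end{equation}
Its last map sends $\omega$ to the field $\xi$ with $dG\wedge du\wedge\omega=\iota_\xi(dy\wedge du)$, where $dy$ and $du$ are the coordinate volume forms.

We claim that \eqref{koszul} is exact outside $T=\cY\cap\supp M$. Off $\cY$, the $du_j$ are part of a basis of $L^1$. Dividing them out leaves the Koszul complex of the $\partial G/\partial y_i$, truncated at its first module of cycles. This is exact, because $\supp M$ has codimension at least $n+1$. At a point of $\cY\setminus T$ we have $G\in J(G)=J_y(G)$, so there are logarithmic vector fields dual to the basis of $\Pi$. Therefore $L^\bullet=\bigwedge\Pi\otimes\bar L^\bullet$, where $\bar L^\bullet$ consists of the forms killed by contraction with these fields. The complex without its last term then resolves $\bar L^{n-1}$. The map $\xi\mapsto\iota_\xi(dy\wedge du)/G$ identifies $Z$ with the forms in $L^{n+r}$ killed by $\Pi$, that is, with $\det\Pi\otimes\bar L^{n-1}$. This proves the claim.

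Let $C_q$ be the cokernel of the arrow into $\Sym^{n-1-q}\Pi\otimes L^q$, and let $C_{-1}=0$. We show by induction that $\pd C_q\leq q$ for $q\leq n-2$. The induction hypothesis gives $\depth_TC_{q-1}>0$. Hence the map $C_{q-1}\to\Sym^{n-1-q}\Pi\otimes L^q$, being injective off $T$, is injective, and the bound for its cokernel $C_q$ follows. In particular $\depth_TC_{n-2}\geq4$. Taking direct images from $V\setminus T$, we find that
\begin{equation}\label{short}
0\to C_{n-2}\to L^{n-1}\to Z\to0
\end{equation}
is exact everywhere.

Next, $\pd J(G)\leq2$. Indeed, since $F$ is stable and its liftable fields are those tangent to $\cY$, there is an exact sequence
\[
0\to\Derlog\cY\to\theta_V\oplus F_*\theta_{\cX}\to F_*\theta(F)\to0.
\]
As $\pd F_*\O_{\cX}=1$, this gives $\pd\Derlog\cY\leq1$, and $\Derlog\cY$ is a first syzygy of $J(G)+(G)=J(G)$.

In case (1), \eqref{short} gives $\pd Z\leq n-1$, and then \eqref{Z} gives $\pd M\leq n+1$. In case (2), the same sequences give $0\neq H^2_\Sigma(L^{n-1})\cong H^2_\Sigma(Z)\cong H^0_\Sigma(M)$ for the stalks at the origin.
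\end{proof}

\section{Residues on the multiple point spaces}\label{residues}

In this section and the next, $F:\cX\to V$ is any finite stable mapping with $\dim V=\dim\cX+1$. Put $B=F_*\O_{\cX}$ and $Q_v=B/\m_vB$, and let $V_k=\{v:\dim Q_v\geq k\}$. Let $V^\circ$ be the open set over which all local algebras are nodal, and let $\Sigma=V\setminus V^\circ$. Corank at least three occurs in codimension $13$ in $V$, and corank two in codimension $7$. In the latter case, asking that the three quadratic relations be multiples of one square imposes five more conditions. Hence
\[
\operatorname{codim}\Sigma\geq12.
\]

Locally on $V$, and for any $c$ not smaller than the corank, $\cX$ is defined by $c+1$ equations $\phi=(\phi_0,\dots,\phi_c)$ in the product of $V$ with a union of disjoint balls in $\C^c$. Stability says that $d\phi:T_vV\oplus Q_v^c\to Q_v^{c+1}$ is onto for every $v$.

Let $R=\C[x_1,\dots,x_c]$, and let $H_k$ be the Hilbert scheme of $k$ points in $\C^c$. Its tautological bundle of algebras is $\cB=\O\oplus\cB_0$, where $\cB_0$ is the kernel of the trace. We put $\O(1)=\det\cB$. The relative Hilbert scheme $\pi:D_k\to V$ of $F$ is the zero scheme of the section $\phi$ of $\cB^{\oplus(c+1)}$, on an open subset of $V\times H_k$. By stability, we have on $D_k$ an exact sequence of vector bundles
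\begin{equation}\label{T}
0\to\cT\to\theta_V\oplus\cB^{\oplus c}\xrightarrow{d\phi}\cB^{\oplus(c+1)}\to0.
\end{equation}
The fibre of $\cT$ at a subscheme consists of the sections of $T\cX$ over it whose image in $TV$ is constant. So $\cT$ does not depend on the embedding.

\begin{definition}
We set $\cE_k^p=\bigwedge^p\cT^*\otimes\O(1)$ and $A_k^p=\pi_*\cE^p_k$.
\end{definition}

Thus $A_0^p=\Omega_V^p$ and $A_1^p=F_*\Omega^p_{\cX}$. Over reduced subschemes $\cT$ is the tangent bundle of $D_k$, and evaluating determinants identifies $\cE^p_k$ with the alternating $p$-forms on the space of ordered $k$-tuples in a fibre of $F$. The definition is suggested by Stapleton's theorem \cite{St} that, for $c=2$, the bundle $\cB^{\oplus 2}$ is the logarithmic tangent bundle of $H_k$.

Suppose that $c\leq2$ or $k\leq3$, so that $H_k$ is smooth (see \cite{Fo} and the proof of Lemma \ref{three}). Vector fields on $\C^c$ induce a map $\cB^{\oplus c}\to TH_k$. By \eqref{T}, the section $\phi$ is transverse to zero, so $D_k$ is smooth of dimension $\dim V-k$. The determinant of $\cB^{\oplus c}\to TH_k$ and the discriminant of $\cB$, which is a section of $\O(-2)$, both vanish simply along the divisor of non-reduced subschemes. Hence $\omega_{H_k}=\O(2-c)$ and $\omega_{D_k}=\O(3)$. When $\cE_k^p$ has no higher direct images, duality for $\pi$ therefore reads
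\begin{equation}\label{duality}
\mathcal Ext^{k+j}(A^p_k,\O_V)\cong R^j\pi_*\big(\textstyle\bigwedge^p\cT\otimes\O(2)\big).
\end{equation}
Since $\det\cT=\O(-1)$, the bundle on the right is $\cE_k^{\dim D_k-p}$.

\begin{proposition}\label{nodal}
Over $V^\circ$ we have $R^j\pi_*\cE^p_k=0$ for $j>0$ and $\pd A^p_k\leq k$, for all $k$ and $p$.
\end{proposition}

\begin{proof}
By \eqref{duality}, the vanishing suffices. The target of a stable multigerm splits as a product with one factor for each branch, and each branch is trivial along the other factors. Then $D_k$ is a disjoint union of products, and the K\"unneth formula reduces us to a monogerm. If its corank is at most one, or if $k\leq1$, then $\pi$ is finite. Otherwise take $c=2$. By the Morse lemma with parameters we may assume that $\phi_0=xy-t(v)$, and $dt\neq0$ by stability.

Let $\Gamma\subset H_k$ be defined by the vanishing of $xy$ in $\cB$ and of the traces of all positive powers of $x$ and $y$. Its points are the ideals of colength $k$ in $\C\{x,y\}/(xy)$. They form a chain of lines $\Gamma_1,\dots,\Gamma_{k-1}$, where $\Gamma_i$ is the closure of the family $(xy,x^i-zy^{k-i})$, $z\in\C^*$; see \cite{Ra}.

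The scheme $\Gamma$ is reduced, with ordinary nodes. By the torus action, it is enough to check this at the ideals $(xy,x^i,y^j)$ with $i+j=k+1$. There, the locus where $xy$ is a scalar in $\cB$ is smooth of dimension $k+1$. The traces of $x,\dots,x^{i-1},y,\dots,y^{j-1}$ have independent differentials on it, as the deformations $(xy,x\,p(x),y\,q(y))$ show. For reasons of weight, these traces vanish on the determinantal family
\[
(x^i-\lambda y^{j-1},\ y^j-\mu x^{i-1},\ xy-\lambda\mu),
\]
which is therefore their zero scheme. In this family $\Gamma$ is given by $\lambda\mu=0$. When $i=1$ or $j=1$, the trace of $y^k$ or of $x^k$ further cuts it down to one axis.

On $\Gamma$, the fields $\alpha\partial_x+\beta\partial_y$ with $\alpha,\beta\in\cB$ and $y\alpha+x\beta=0$ form a bundle $\cT'$ of rank $k+1$. It is a sum of line bundles $\cT_0,\dots,\cT_k$. To describe them on $\Gamma_i$, let $s$ generate the line bundle $(x^i,y^{k-i})\cB$, which has degree one. Then $\cT_a|_{\Gamma_i}$ is as follows:
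\[
\begin{array}{c|c|c}
 &\text{generator}&\text{degree}\\ \hline
a\leq i-2&x^{a+1}\partial_x&0\\
a=i-1&s\,\partial_x&1\\
a=i&zy^{k-i-1}\partial_x-x^{i-1}\partial_y&-1\\
a=i+1&s\,\partial_y&1\\
a\geq i+2&y^{k-a+1}\partial_y&0
\end{array}
\]
These descriptions agree at the nodes $(xy,x^{i+1},y^{k-i})$. As $\O(1)$ has degree one on each $\Gamma_i$, the bundle $\bigwedge^e\cT'^*\otimes\O(1)$ is a sum of line bundles with degrees $1-\epsilon_{i-1}+\epsilon_i-\epsilon_{i+1}$ on $\Gamma_i$, where $\epsilon_a\in\{0,1\}$. All these degrees are at least $-1$, and the neighbours of a component of degree $-1$ have positive degree. Such a line bundle has no $H^1$. Indeed, a section of its Serre dual vanishes on the components of positive degree. Each remaining subchain is a single line of degree $-1$ or has all degrees zero, so the section vanishes there too.

The central fibre of $D_k\to V\times\Sym^k\C^2$ is a closed subscheme of $\Gamma$. On it, $\cT$ is a subbundle of the sum of $\cT'$ and a trivial bundle. So the restriction of $\cE_k^p$ is a quotient of a sum of the line bundles just considered, and it has no $H^1$. The fibres have dimension at most one, so the first direct image commutes with restriction to a fibre, and it vanishes by Nakayama's lemma. Finally, the image of $D_k$ in $V\times\Sym^k\C^2$ is finite over $V$.
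\end{proof}

On the open set $V^{\rm nc}$ where $Q_v$ is reduced, $\cY$ has normal crossings. Let $W_kL^q\subset L^q$ consist of the forms which, on $V^{\rm nc}$, are locally sums of terms with at most $k$ logarithmic factors. Then $W_qL^q=L^q$, and $W_0L^q=\Omega_V^q$ by Hartogs' theorem. On $V^{\rm nc}$, the Poincar\'e residue gives exact sequences
\begin{equation}\label{res}
0\to W_{k-1}L^q\to W_kL^q\to A_k^{q-k}\to0.
\end{equation}

Let $V^{\rm s}$ be the open set where the fibre is reduced except possibly for one point of length two. We have
\begin{equation}\label{simple}
\operatorname{codim}\big((V_k\cap V^\circ)\setminus V^{\rm s}\big)\geq k+2.
\end{equation}
Indeed, the subschemes of $\C^2$ of length $\ell$ supported at $s$ points form a set of dimension $\ell+s$ \cite{Br}. By \eqref{T}, $\phi$ stays transverse to zero on strata that are invariant under coordinate changes. So such fibres occur in codimension at least $2\ell-s$, which gives \eqref{simple}.

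\begin{proposition}\label{residue}
The sequences \eqref{res} extend to exact sequences of coherent sheaves on $V^\circ$, and $\pd W_kL^q\leq k$ there.
\end{proposition}

\begin{proof}
Consider first the cross-cap $(x,b)\mapsto(a,b,t)=(xb,b,x^2)$, with $G=a^2-b^2t$. Here $D_2$ is the $t$-axis and $\cT$ is generated by $t\partial_t$. So $A_2^0$ and $A_2^1$ are generated by $x=\sqrt t$ and by $dx$. Put
\[
\alpha=\frac{dG}G,\qquad
\beta=\sqrt t\;d\log\frac{a-b\sqrt t}{a+b\sqrt t}=\frac{2bt\,da-2at\,db-ab\,dt}{G}.
\]
Up to sign, the first residues of $\alpha,\beta,d\beta$ are $1,x,dx$, which generate $F_*\Omega_{\cX}^\bullet$ over $\Omega_V^\bullet$. Conversely, the residue of any form in $W_1$ is holomorphic, by Hartogs' theorem on $\cX$. The second residues of $\alpha\wedge\beta$ and $da\wedge db\wedge dt/G$ are non-zero constant multiples of $x$ and $dx$. The latter form generates $L^3$, and any form in $L^2$ is its contraction with a field $\xi$ tangent to $\cY$. Such a field vanishes at the origin, so the residue $\pm\xi(t)/2x$ lies in $A_2^0$. This proves exactness for the cross-cap.

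Near a point of $V^{\rm s}\setminus V^{\rm nc}$, the divisor is the union of a cross-cap and a normal crossing divisor in separate variables. Then $L^\bullet$ is the exterior tensor product of the two algebras of logarithmic forms, since both sheaves are reflexive and they agree in codimension one. The product filtration has graded pieces $A_k^\bullet$. These have no sections supported off $V^{\rm nc}$, so the product filtration is $W$. Hence \eqref{res} is exact on $V^{\rm s}$.

Now argue by induction on $k$. The sequence is trivially exact off $V_k$, so it is exact off the set in \eqref{simple}. Along that set $W_{k-1}L^q$ has depth at least three, by induction, and $A_k^{q-k}$ has depth at least two, by Proposition \ref{nodal}. Sections of $W_kL^q$ extend across it because $L^q$ is reflexive. Taking direct images gives exactness on $V^\circ$, and with it coherence and the bound.
\end{proof}

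\begin{lemma}\label{extend}
Let $k\leq q\leq7$. Suppose that for each $i\leq k$ the sheaf $A_i^{q-i}|_{V^\circ}$ has a coherent extension to $V$ of projective dimension at most $q$. Then $W_kL^q$ is coherent and $\pd W_kL^q\leq q$ on $V$.
\end{lemma}

\begin{proof}
Sheaves of projective dimension at most $7$ have depth at least $5$ along $\Sigma$. So the last paragraph of the preceding proof applies to the inclusion $V^\circ\subset V$.
\end{proof}

\section{Vanishing theorems on Hilbert schemes}

For a bundle $\cF$ on $H_k$, let $\cd\cF$ be the least integer $t\geq0$ such that $H^j(H_k,\cF)=0$ for all $j>t$. These groups compute the higher direct images on the affine variety $\Sym^k\C^c$. When $H_k$ is smooth, $\O_{D_k}$ has a Koszul resolution with terms
\[
\cN_a=\textstyle\bigwedge^a\big(\cB^{*\oplus(c+1)}\big).
\]
Consequently, if $\cd(\cF\otimes\cN_a)\leq a+b$ for all $a$, then $R^j\pi_*(\cF|_{D_k})=0$ for $j>b$. We use freely that $\O$ is a summand of $\cB$, and that $\cB^*(1)=\bigwedge^{k-1}\cB$ is a summand of a tensor power of $\cB$.

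\begin{lemma}\label{criterion}
Suppose that $H_k$ is smooth and that, for all $a$,
\begin{align}
\cd\big(\textstyle\bigwedge^e(\cB^{*\oplus c})\otimes\cB^{*\otimes b}\otimes\cN_a(1)\big)&\leq a+b\quad\text{whenever }e+b\leq p,\label{V1}\\
\cd\big(\cB^{\otimes p}\otimes\cN_a(2)\big)&\leq a.\label{V2}
\end{align}
Then $\pd A_k^p\leq k+p$.
\end{lemma}

\begin{proof}
By \eqref{T}, $\bigwedge^p\cT^*$ has a left resolution with $b$-th term
\begin{equation}\label{leftres}
\Sym^b\big(\cB^{*\oplus(c+1)}\big)\otimes\textstyle\bigwedge^{p-b}\big(\Omega^1_V\oplus\cB^{*\oplus c}\big).
\end{equation}
So \eqref{V1} shows that $\cE^p_k$ has no higher direct images. The dual right resolution has length $p$, so \eqref{V2} shows that \eqref{duality} vanishes for $j>p$.
\end{proof}

\begin{proposition}\label{two}
We have $\pd A_2^p\leq p+2$ if $p\leq2$, and for all $p$ if $c=2$.
\end{proposition}

\begin{proof}
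The scheme $H_2$ is the product of $\C^c$ with the total space of $\O(-2)$ over $\PP^{c-1}$, and $\cB_0=\O(1)$. Thus $\O(t)$ has higher cohomology only if $t\leq-c$, and then only in degree $c-1$. In particular $\cd\O(t)\leq\max(0,-t-1)$. The bundles in \eqref{V1} are sums of $\O(t)$ with $t\geq-1-a-b$, and those in \eqref{V2} are sums of $\O(t)$ with $t\geq2-a$.
\end{proof}

\begin{proposition}\label{plane}
If $c=2$ and $k+p\leq6$, then $\pd A_k^p\leq k+p$.
\end{proposition}

\begin{proof}
Let $h(s,m,l)$ be the supremum over $k$ of $\cd\big(\cB^{\otimes m}\otimes\cB^{*\otimes l}(s)\big)$. Haiman \cite[Theorem 2.1]{Ha} proved that the tensor powers of $\cB$ have no higher cohomology. Hence $h(s,m,l)=0$ for $l\leq s$.

We use the nested Hilbert scheme, as in the recursion of \cite{EGL}. It is smooth, with projections
\[
H_{k-1}\times\C^2\xleftarrow{\ \sigma\ }H_{k-1,k}\xrightarrow{\ \tau\ }H_k.
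\]
The map $\sigma$ identifies it with $\PP(\mathcal I)$, where $\mathcal I$ is the universal ideal. Its tautological line bundle $\cL$ is the kernel of $\tau^*\cB\to\sigma^*\cB$, and its canonical bundle is $\cL^{-1}$. It is a resolution of the universal family over $H_k$, which has rational singularities \cite{So}. Thus $\bR\tau_*\O=\cB$ and, by duality, $\bR\tau_*\cL^{-1}=\cB^*$.

Since $\mathcal I$ has rank one and projective dimension at most one, the Koszul resolution of $\PP(\mathcal I)$ in a projective bundle shows that $\bR\sigma_*\cL^i$ is the derived $i$-th symmetric power of $\mathcal I$, for $i\geq0$. Its dual is $\bR\sigma_*\cL^{-1-i}$. The Koszul complex of the two multiplication operators on $\cB$ represents $\mathcal I$ by a complex $\cB\to\cB^{\oplus2}\oplus\O\to\cB$ in degrees $-1,0,1$. So $\bR\sigma_*\cL^i$ is represented in degrees at most $i$ by sums of summands of $\cB^{\otimes i}$. The same holds for $\bR\sigma_*\cL^{-1-i}$, with $\cB^{*\otimes i}$.

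For $l\geq1$, replace one factor $\cB^*$ by $\bR\tau_*\cL^{-1}$ and filter the pull-backs of the other factors. We find that $h(s,m,l)$ is at most the largest of the numbers
\[
\begin{cases}
i+h(s,\,m-\alpha+i,\,l-1-\beta)&\text{if }i\geq0,\\
i'+h(s,\,m-\alpha,\,l-1-\beta+i')&\text{if }i'=-1-i\geq0,
\end{cases}
\]
where $0\leq\alpha\leq m$, $0\leq\beta\leq l-1$ and $i=s-1+\alpha-\beta$. This yields in turn
\begin{gather*}
h(0,0,1)=0,\qquad h(0,0,2)\leq1,\\
h(1,0,2)=0,\qquad h(1,0,3)\leq1,\qquad h(1,0,4)\leq2,\\
h(2,1,3)\leq2,\qquad h(2,0,4)\leq3.
\end{gather*}

We may assume that $k\geq3$. The fibres of $H_k\to\Sym^k\C^2$ have dimension at most $k-1$ \cite{Br}, so in \eqref{V1} we may assume that $a+b\leq k-2$. Then $e+a+b\leq4$, and the second line proves \eqref{V1} for $e\leq2$. If $e=3$, then $k=3$ and $a+b\leq1$. The only summand of $\bigwedge^3(\cB^{*\oplus2})\otimes\O(1)$ not yet covered is $\bigwedge^3(\cB_0^{*\oplus2})\otimes\O(1)=\cB_0^{*\oplus2}$, and the first line deals with it. In \eqref{V2} we may likewise assume that $a+p\leq4$. Haiman's theorem covers $a\leq2$, and the third line covers $a=3,4$.
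\end{proof}

In arbitrary corank we need the following lemma. Its proof estimates the weights of local cohomology along unstable strata, a method we take from \cite{Te}.

\begin{lemma}\label{three}
Let $k=3$ and $c\geq2$, and let $\cP$ be a summand of a tensor power of $\cB$.
\begin{enumerate}
\item We have $\cd(\cP\otimes\cN_a)\leq a$ for $a\geq0$, and $\cd(\cP\otimes\cN_a(1))\leq a-1$ for $a\geq1$.
\item The map $H^0(\cP)\otimes R\to H^0(\cP\otimes\cB)$ is onto.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $\cP$ is a tensor power. Let $B_0=\C^2$. By \cite{Mi}, the commutative algebra structures on $\C\oplus B_0$ with trace-zero part $B_0$ correspond, through the cubic $b\mapsto b\wedge b^2$, to the elements of $\mathsf C=\operatorname{Hom}(\Sym^3B_0,\det B_0)$. The frame bundle of $\cB_0$ is thus the open subset of
\[
\mathsf M=\mathsf C\times(\C\oplus B_0)^c
\]
where the $c$ elements generate the algebra. Let $b_1,\dots,b_c$ be their components in $B_0$. The complement has two smooth strata. On $S_2$, of codimension $2c$, all the $b_i$ vanish. On $S_1$, of codimension $c$, they span a line $B_1$ on which the cubic vanishes.

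(1) The bundle in question comes from a representation $E$ of $GL(B_0)$. For $j\geq1$, its $H^j$ is the invariant part of $H^{j+1}_{S_1\cup S_2}(\mathsf M,\O\otimes E)$. Put $\epsilon=1$ for $\cP\otimes\cN_a$ and $\epsilon=0$ for $\cP\otimes\cN_a(1)$. Every weight $(\nu_1,\nu_2)$ of $E$ satisfies
\[
-\nu_i\leq c+\epsilon,\qquad-\nu_i\leq a,\qquad-\nu_1-\nu_2\leq a.
\]
We show that a non-zero invariant class along either stratum forces $j+1\leq a+\epsilon$.

The local cohomology of $\O$ along $S_2$ lies in degree $2c$. Its central weights are at least $2c$, since $\mathsf C^*$ has central weight one. So a non-zero invariant gives $j+1=2c\leq a$.

The stratum $S_1$ is induced from the stabiliser of $B_1$, acting on $\mathsf C'\times\C^c\times(B_1^c\setminus0)$, where $\mathsf C'\subset\mathsf C$ is a hyperplane. Write $(\nu_1,\nu_2)$ for the weight of $B_1^{\nu_1}\otimes(B_0/B_1)^{\nu_2}$. The coordinates on $\mathsf C'$ have weights $(1,0),(0,1),(-1,2)$. The normal bundle $N$ of $S_1$ has a presentation
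\[
0\to(-1,1)\to(0,1)^{\oplus c}\oplus(-2,1)\to N\to0.
\]
Filter the local cohomology sheaf with quotients $\det N\otimes\Sym^tN$. The cohomology of the unipotent radical is computed by a two-term complex, whose term of degree one is twisted by $(-1,1)$. A non-zero invariant therefore requires a product of weight zero and total degree $j+1$, made of:
\begin{itemize}
\item a weight $\nu$ of $E$, and $\det N$, of weight $(-1,c)$ and degree $c$;
\item a class of weight $(w,0)$ in $H^0$ or $H^{c-1}$ of $B_1^c\setminus0$, with $w\geq c$ in the second case;
\item any number of factors of weight $(1,0)$ and degree $0$;
\item extra factors, of weight $(0,1)$, $(-2,1)$ or $(-1,2)$ and degree $0$, or of weight $(-1,1)$ and degree $\pm1$.
\end{itemize}
The second weights of the extra factors add up to $\delta=-\nu_2-c\leq\epsilon$. So there are exactly $\delta\leq1$ of them, and $(-1,2)$ does not occur. In the case of $H^0$ we get $j+1\leq c+\delta=-\nu_2\leq a$. In the case of $H^{c-1}$, the degree of an extra factor exceeds the sum of its two weights by at most one. Hence $j+1\leq-\nu_1-\nu_2+\delta\leq a+\epsilon$.

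(2) As $c\geq2$, the sections of $\cB_0^{\otimes l}$ are the covariants $\mathsf M\to B_0^{\otimes l}$. By the first fundamental theorem for $GL(B_0)$, they are generated by contractions of the $b_i$ with copies of the multiplication tensor $B_0\otimes B_0\to B_0$. Each of these tensors has a single output. So a contraction is an invariant function times a tensor product of $l$ iterated products of the $b_i$. Each iterated product is a polynomial in $x_1,\dots,x_c$ with invariant coefficients. Thus $H^0(\O)\otimes R^{\otimes l}\to H^0(\cB^{\otimes l})$ is onto for every $l$, and (2) follows.
\end{proof}

\begin{proposition}\label{four}
In any corank, $\pd A_3^p\leq p+3$ for $p\leq1$, and $A_4^0|_{V^\circ}$ has a coherent extension of projective dimension at most $4$.
\end{proposition}

\begin{proof}
The first assertion follows from Lemmas \ref{criterion} and \ref{three}. Since $H_4$ may be singular, we also prove the second one on $D_3$.

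Locally $B$ is the cokernel of a symmetric $m\times m$ matrix over $\O_V$ \cite{MP}. On $D_3$, let $\cK=\ker(\O^m\to\cB)$ and $\cC=\ker(\pi^*B\to\cB)$. The matrix takes values in $\cK$, so by symmetry it induces a symmetric presentation
\[
0\to\cK^*\to\cK\to\cC\to0.
\]
The first map is injective because $\cC$ is supported over $V_4$, whereas by stability a generic point of $D_3$ is an ordinary triple point.

Let $i\in\{1,2\}$. By Lemma \ref{three}(1), the bundles $\O(i)$, $\cB(i)$ and $\cB^*(i)$ have no higher direct images, and sections of $\cB(i)$ on $D_3$ extend to $V\times H_3$, locally over $V\times\Sym^3\C^c$. By Lemma \ref{three}(2), the map $\pi_*\O(i)^m\to\pi_*\cB(i)$ is then onto. Hence $\cK(i)$, $\cK^*(i)$ and $\cC(i)$ have no higher direct images. Put $C=\pi_*\cC(1)$. Since $\mathcal Ext^1(\cC,\O_{D_3})\cong\cC$, duality gives
\[
\mathcal Ext^{4+j}(C,\O_V)\cong R^j\pi_*\cC(2)=0\qquad(j>0).
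\]
So $C$ is supported on $V_4$ and $\pd C\leq4$.

Over $V^{\rm s}$ the maps $\pi$ are finite and $A_k^0=\bigwedge^kB$. This is immediate for an immersion and for a cross-cap, and it passes to products. So over $V^{\rm s}$ we have
\[
C=\ker\big(\textstyle\bigwedge^3B\otimes B\to\pi_*\cB(1)\big).
\]
The comultiplication $\bigwedge^4B\to\bigwedge^3B\otimes B$ lands in $C$, because $\bigwedge^4\cB=0$, and it is split by a multiple of the exterior product. Thus $A_4^0$ is a summand of $C$ over $V^{\rm s}$. Both sheaves have depth at least two along the set in \eqref{simple}, so the splitting extends to $V^\circ$. The corresponding idempotent of $C$ extends across $\Sigma$, and its image is the required extension.
\end{proof}

\section{Proof of the generalised Mond conjecture in the three ranges}

\begin{theorem}\label{tame}
Let $F:\cX\to V$ be a finite stable mapping with $\dim V=\dim\cX+1$. Then $\pd L^q\leq q$ for $q\leq4$. The same holds for $q\leq6$ if $F$ has corank at most two, and for all $q$ if its local algebras are nodal.
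\end{theorem}

\begin{proof}
The nodal case is Proposition \ref{residue}. For the other two, apply Lemma \ref{extend} with $k=q$. The sheaves $A_0^p$ are locally free and $\pd A_1^p\leq1$. The remaining sheaves are covered by Propositions \ref{two} and \ref{four} when $q\leq4$, and by Proposition \ref{plane} in corank two.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
A stable unfolding of $(X,f)$ has the same local algebras as $f$. In each of the three cases, Theorem \ref{tame} therefore gives $\pd L^q\leq q$ for all $q\leq n-1$. Proposition \ref{reduction}(1) yields \eqref{formula}. If $Y$ is weighted homogeneous, then $K(g)=0$ by Euler's identity.
\end{proof}

\section{Failure of the conjecture outside these ranges}

We first show that Theorem \ref{tame} is optimal. Consider the following two systems $\phi^0$ of $c+1$ forms of degree $d$ in $c$ variables, and their algebras $Q=R/(\phi^0)$:
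\[
\begin{array}{c|c|c|c|c}
&(c,d)&\phi^0&\text{Hilbert function}&q\\ \hline
\text{(A)}&(3,2)&(xy,\,xz,\,yz,\,x^2+y^2+z^2)&1,3,2&5\\
\text{(B)}&(2,3)&(x^2y,\,xy^2,\,x^3-y^3)&1,2,3,1&7
\end{array}
\]
In both cases $q=d+c(d-1)$. Let $V=(R_{<d})^{c+1}$ and $\phi(v,x)=\phi^0(x)+v(x)$, and let $F$ be the projection of $\cX=\{\phi=0\}$ to $V$. Give the variables $x_i$ weight one and the equations weight $d$. The coordinates of $V$ then have positive weights, and $F$ is finite. The span of $\phi^0$ is apolar to a general pencil of conics in (A), and to a general binary cubic in (B). So its $GL_c$-orbit in the Grassmannian is open. Since $Q$ vanishes in degrees above $d$, this shows that $F$ is stable at the origin, and hence everywhere.

\begin{proposition}\label{models}
In both cases, $\depth_\Sigma L^q=2$ at the origin.
\end{proposition}

\begin{proof}
We work with graded algebraic sheaves, and write $W_k=W_kL^q$. It suffices to prove that $H^1(V^\circ,L^q)=H^2_\Sigma(V,L^q)$ is non-zero in weight $d$, because the support of $\mathcal Ext^2(\O_\Sigma,L^q)$ is then a non-empty cone.

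The fibres of $D_k\to V$ have dimension at most $10-k$. It is enough to see this over the origin. In (A) that fibre lies in the Grassmannian of quotients of dimension $k-1$ of a space of dimension $5$. In (B) it has dimension at most $k-1$ for $k\leq5$, it is the projectivised socle for $k=6$, and it is a point for $k=7$. Consequently,
\begin{equation}\label{small}
\dim\pi^{-1}(\Sigma)\leq\dim V-k-2.
\end{equation}

\emph{Step 1: a class on $D_d$.} Put $p=c(d-1)$. Let $U=R_1$, of weight one, and let $E$ be the span of the equations, of weight $d$. With their weights, the bundles in the dual of \eqref{T} are $\cB^*\otimes E$ and $\Omega_V^1\oplus(\cB^*\otimes U)$. The tensor product of \eqref{leftres}, the Koszul complex and $\O(1)$ is a resolution $\cR_\bullet$ of $\cE^p_d$ on $V\times H_d$. The fibres of $H_d\to\Sym^d\C^c$ have dimension at most two, so $H^2$ is right exact on coherent sheaves.

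We have $H^2(\cR_0)=0$. Indeed, $\cR_0$ is a sum of bundles $\bigwedge^e(\cB_0^*\otimes U)\otimes\O(1)$. In (A) these are sums of $\O(t)$ with $t\geq-2$. In (B), the cases $e\leq3$ were treated in Proposition \ref{plane}. For $e=4$ we get $\O(-1)$, a summand of $\cB(-1)=\bR\tau_*(\sigma^*\O(-1)\otimes\cL^{-1})$. The cohomology of the latter is that of $\O(-1)$ on $H_2\times\C^2$, which vanishes in degree two. It follows that $H^1(\cE_d^p)$ maps onto $H^2(\cR')$, where $\cR'=\operatorname{coker}(\cR_2\to\cR_1)$.

Let $P\subset\{0\}\times H_d$ be the reduced surface of subschemes supported at the origin. On $P$ we have $\m^d\cB=0$ and $\cB_0=\m\cB$. So $\phi$ vanishes there, and its derivatives in $x$ kill $\cB_0$. Therefore the projection of $\cR_1$ onto
\[
\cF=\big(E\otimes\cB_0^*\otimes\det(\cB_0^*\otimes U)\otimes\O(1)\big)\big|_P,
\]
in which $E\otimes\cB_0^*$ comes from the Koszul term $\cN_1$, factors through $\cR'$.

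In (A), $P=\PP^2$ and $\cF=E\otimes\omega_P$. In (B), $P$ is resolved by the ruled surface $\tilde P$ of flags of ideals $I_3\subset I_2\subset\m$, where $I_j$ has colength $j$. Put $\cL_2=\m/I_2$ and $\cL_3=I_2/I_3\subset\cB_0$. Then $\tilde P=\PP(I_2/\m I_2)$ over $\PP^1$, and $\det(I_2/\m I_2)=\cL_2\otimes\det U$. Hence
\[
\omega_{\tilde P}=\cL_2^{-1}\otimes\cL_3^{-2}\otimes(\det U)^2,
\]
and $\cB_0^*\to\cL_3^{-1}$ maps the pull-back of $\cF$ onto $E\otimes\omega_{\tilde P}$. Pull-back to $\tilde P$ is onto on $H^2$, by the Leray sequence. In both cases $H^1(D_d,\cE^p_d)$ maps onto $E$, so it is non-zero in weight $d$.

\emph{Step 2: a class in $W_d$.} By \eqref{small}, restriction to $\pi^{-1}(V^\circ)$ is injective on $H^1(\cE^p_d)$. By Proposition \ref{nodal}, $H^1(V^\circ,A_d^p)$ is thus non-zero in weight $d$. Lemma \ref{extend} and Proposition \ref{two} give $\pd W_{d-1}\leq7$, so $H^2(V^\circ,W_{d-1})=0$. Hence $H^1(V^\circ,W_d)$ is non-zero in weight $d$.

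By \eqref{res}, it remains to show that for $d<k\leq q$ every section of $A_k^{q-k}$ on $V^\circ$ of weight $d$ lifts to $W_k$.

\emph{Step 3: charts.} Let $H_k^\circ\subset H_k$ be the open set where all the maps $R_{\leq i}\to\cB$ have maximal rank, and let $D_k^\circ$ be its preimage in $D_k$. Let $e$ be minimal with $\dim R_{\leq e}\geq k$. Then $H_k^\circ$ is covered by affine charts on which a basis of $\cB$ is given by all monomials of degree less than $e$ and some of degree $e$. The ring of a chart is generated by the coefficients of the other monomials in this basis, so it has non-negative weights. The same then holds for its preimage in $D_k$.

The set $D_k^\circ$ meets every component of $\pi^{-1}(V^\circ)$. It is non-empty, by the Hilbert function of $Q$. If $H_k$ is smooth, then $D_k$ is smooth, and it is connected because the central fibre is connected \cite{Fo}. This leaves $k=4,5$ in (A).

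For $k=5$, the socle of $Q$ is its part of degree two. So $D_5^\circ$ contains the central fibre, and therefore equals $D_5$. For $k=4$, suppose that a subscheme of length four of a fibre lies in a plane $\ell=a$. Then $\dim Q/\ell Q\geq4$ by semicontinuity, which forces $\ell$ to be a multiple of a coordinate, say $\ell=x$. The subscheme is not collinear, since the quadrics $\phi^0_i$ have no common zero in $\PP^2$. The equations $\phi_0$ and $\phi_1$ are affine-linear on the plane, so they vanish identically on it. These are six conditions with one free parameter $a$. Such $v$ form a set of codimension five, whereas each component of $\pi^{-1}(V^\circ)$ has image of codimension four.

\emph{Step 4: the case $k\geq d+2$.} By \eqref{small}, a section extends to the normalisation of the closure of $\pi^{-1}(V^\circ)$. Over a chart, the ring of this normalisation has non-negative weights. There $\cT^*$ is generated in weights at least $1-e$, and $\O(1)$ is generated in the total degree of the basis. So the weight of a non-zero section is at least $3$ and $5$ for $k=4,5$ in (A), and at least $6-2$, $8-1$ and $11$ for $k=5,6,7$ in (B). All these numbers exceed $d$, so there is nothing to lift.

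\emph{Step 5: the case $k=d+1$.} Here $q-k=d$ and $e=d-1$. Put $\mathcal J=\ker(R_{<d}\otimes\O\to\cB)$ and $\cG=\mathcal J^*\otimes E$. Then $\rho:D_k^\circ\to H_k^\circ$ is an affine bundle modelled on $\cG^*$, and there is an exact sequence
\[
0\to\rho^*(\cB^*\otimes U)\to\cT^*\to\rho^*\cG\to0.
\]
Thus $\rho_*\cE_k^d$ has an increasing filtration with quotients
\[
\textstyle\bigwedge^{d-i}(\cB^*\otimes U)\otimes\O(1)\otimes\bigwedge^i\cG\otimes\Sym^j\cG,
\]
starting with $i=j=0$.

The quotients with $i+j>0$ have no sections of weight $d$. To see this, restrict them to the fixed locus of $\C^*$ in $H_k^\circ$, which is a plane $\PP^2$ on which $\cG$ has weight one. In (A) all their weights there are at least $3>d$. In (B), $\O(1)$ has weight $4$, and $\cB^*\otimes U$ has non-negative weights apart from a summand $\O(-1)^{\oplus2}$ of weight $-1$. So all their weights are at least $3=d$, and a section of weight $3$ is determined by its restriction to $\PP^2$. The part of weight $3$ is a sum of copies of $\mathcal J^*(-1)=T\PP^2(-2)$, which has no sections.

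A section of weight $d$ therefore comes from $\bigwedge^d(\cB^*\otimes U)\otimes\O(1)$ on $H_k^\circ$. It defines an alternating $d$-form on the space of $k$-tuples of distinct points of $\C^c$ that are not all on one line. The complement of this space has codimension two, so the form is polynomial. It is then a sum of alternations of products $\alpha_1\boxtimes\dots\boxtimes\alpha_k$ of homogeneous forms on $\C^c$. Since $H^1(V^\circ,\Omega_V^\bullet)=0$, each $\alpha_i|_{\cX}$ is the residue of a homogeneous form $\tilde\alpha_i\in W_1L^\bullet$. Up to a non-zero constant, $\tilde\alpha_1\wedge\dots\wedge\tilde\alpha_k\in W_k$ lifts the corresponding alternation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{sharp}(1)]
For $n=6$ and corank at most two, use Theorem \ref{main}. A local algebra of corank at least three deforms to the algebra (A): first lower the corank to three, and then make the quadratic terms generic. An algebra $\C\{x,y\}/I$ with $I\subset\m^3$ deforms to (B), by making the cubic terms generic. A stable unfolding of $f$ thus has points arbitrarily close to the origin whose fibre is (A) or (B), respectively. Here the product structure of stable multigerms lets us move away any other points of the fibre.

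Stable germs with the same local algebra are equivalent up to trivial unfoldings. By Proposition \ref{models}, the closed support of $\mathcal Ext^2(\O_\Sigma,L^q)$ therefore contains the origin, where $q=5$ or $q=7$, respectively. For $n=q+1$, Theorem \ref{tame} gives the hypothesis of Proposition \ref{reduction}. So $M$ has a non-zero element killed by a power of $G$, and \eqref{formula} fails.
\end{proof}

For the second part we use generic germs of coprime degrees, as Farnik, Jelonek and Ruas \cite{FJR} and Rim\'anyi \cite{Ri} do in other settings.

\begin{proof}[Proof of Theorem \ref{sharp}(2)]
Fix large pairwise coprime integers $d_0,\dots,d_c$. Choose generic forms $p_i(x)$ of degree $d_i$ in $x\in\C^c$, and generic forms $r_{ij}(s,x)$ of degree $d_i-1$. Write $p=(p_i)_i$ and $r_j=(r_{ij})_i$. For $n\leq14$, put
\[
f_n(w_1,\dots,w_{n-c},x)=\Big(w,\ p(x)+\sum_{j=1}^{n-c}w_j^2\,r_j(w_j^2,x)\Big).
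\]
This germ is finite, has corank $c$, and is weighted homogeneous with weight $1$ for $w$ and $2$ for $x$.

We check that $f_n$ is stable off the origin, and so $\A$-finite. In the nice dimensions, stability follows from the transversality of multijets of bounded order, at no more than $n+2$ points of a fibre, to finitely many contact-invariant strata. By Sard's theorem, it holds generically wherever the coefficients move these jets independently. Only the jets in $x$ matter, since they determine the contact classes. For fixed $w\neq0$, the $i$-th component of the sum is an arbitrary polynomial in $x$ of degree less than $d_i$, so this case is settled.

For $w=0$, it suffices that $p:\C^c\to\C^{c+1}$ be stable off the origin. At each $x\neq0$ at least two of the $p_i$ are non-zero, so $p(\lambda x)=p(x)$ forces $\lambda=1$ by coprimality. Distinct points of a fibre are thus never proportional. At such points, forms of large degree have arbitrary jets, as required.

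Let $F_0$ be the germ of the projection of $\{p(x)+v(x)=0\}$ to $V_0=(R_{\leq N})^{c+1}$. It is stable for large $N$. After adding a trivial factor to $V_0$, its image has an equation $G(v)\in J(G)$. The germ $f_n$ is the pull-back of $F_0$ by
\[
\gamma(y)=\sum_jw_j^2\,r_j(w_j^2,\cdot)-z,\qquad y=(w,z)\in\C^{n-c}\times\C^{c+1}.
\]
So $\mathrm{id}_{\C^{n+1}}\times F_0$, with parameters $u=v-\gamma(y)$, is a stable unfolding of $f_n$. Its relative Jacobian module is
\[
M_n=\frac{J(G)\,\C\{y,v\}}{\big(dG(\partial\gamma/\partial y_1),\dots,dG(\partial\gamma/\partial y_{n+1})\big)}.
\]

Let $n_0=8$ if $c=2$, and $n_0=6$ if $c=3$. By the proof of part (1), $M_{n_0}$ has a non-zero element killed by a power of $G$. For $n\geq n_0$, the relations of $M_{n_0}$ are among those of $M_n$, because the variables $w_j$ are separated in $\gamma$. This gives a homomorphism $M_{n_0}\to M_n$. Setting the new variables equal to zero kills the new relations, and so defines a left inverse. Hence $M_n$ also has a non-zero element killed by a power of $G$, and it is not free over $\O_r$. Since the image of $f_n$ is weighted homogeneous, $K(g)=0$ for each of its reduced equations. Theorem \ref{FN} now gives $\mu_I(f_n)<\codimAe(f_n)$.
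\end{proof}

The threshold in corank two can already be seen on a classical family.

\begin{example}
Let $X\subset\C^{n+3}$ be the cone defined by three general cubic forms, with $2\leq n\leq8$, and let $f:X\to\C^{n+1}$ forget two coordinates. Then $f$ is the pull-back of the stable mapping (B) by a general weighted homogeneous map $\C^{n+1}\to V$. The value of such a map at a non-zero point is arbitrary, so the transversality argument above shows that $(X,f)$ is $\A$-finite. Theorems \ref{main} and \ref{sharp}(1) give $\mu_I(X,f)=\codimAe(X,f)$ for $n\leq7$, and $\mu_I(X,f)<\codimAe(X,f)$ for $n=8$.
\end{example}

\end{document}
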